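\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\Lie}{\mathcal L}
\newcommand{\jj}{\mathbf j}
\newcommand{\ee}{\mathfrak e}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Maximal development of small solutions]{On the maximal development of small solutions of quasilinear wave equations}
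\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equations $g^{\alpha\beta}(\pa\phi)\pa_\alpha\pa_\beta\phi=0$ in $\R^{3+1}$ with no null condition. They include the equations of irrotational compressible fluids. We prove that all sufficiently small, smooth, compactly supported data have a unique maximal globally hyperbolic development. No symmetry, genericity or non-degeneracy is assumed. The first derivatives of the solution decay at the linear rate throughout the development. Its future boundary, if not empty, is a Lipschitz graph made of a set of shock points and a Cauchy horizon issuing from them. We also determine the limiting position of this boundary in the wave zone as the size of the data tends to zero.

The proof uses no eikonal function. An explicit contact transformation turns the equation into a degenerate hyperbolic equation of Monge--Amp\`ere type. For the new unknown we prove bounds of every order which stay uniform as the shocks form, on the causal past of an arbitrary point.
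\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem in $\R^{3+1}$ for
\begin{equation}\label{eq}
g^{\alpha\beta}(\pa\phi)\,\pa_\alpha\pa_\beta\phi=0,\qquad (\phi,\pa_t\phi)|_\Sigma=(\phi_0,\phi_1),
\end{equation}
where $\Sigma$ is a slice of constant time. The inverse Lorentzian metric $g^{\alpha\beta}$ is a smooth function on an open neighbourhood of $0\in\R^4$, and $g(0)=m=\mathrm{diag}(-1,1,1,1)$. Greek indices run from $0$ to $3$, Latin indices from $1$ to $3$, and $\Box=-\pa_t^2+\Delta$. With $g^{\alpha\beta\gamma}$ the derivative of $g^{\alpha\beta}$ at $0$ with respect to $\pa_\gamma\phi$, we set
\begin{equation}\label{Gamma}
\Gamma(y)=-\tfrac12 g^{\alpha\beta\gamma}\xi_\alpha\xi_\beta\xi_\gamma,\qquad \xi=(1,-y),\quad y\in\R^3 .
\end{equation}
The null condition says that $\Gamma=0$ on $\mathbb S^2$. We make no assumption on $\Gamma$.

\subsection{Main problem}
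When the null condition fails, small solutions of \eqref{eq} break down in finite time. Wang \cite{W1} proved, for a wider class of equations, that they nevertheless exist for all time outside a slightly spacelike cone. That paper also asks whether a stability result holds in the interior for small compactly supported data. Both matters belong to one problem: \emph{find the largest region in which the data determine a classical solution, and describe the solution up to its boundary.}

The natural candidate is the maximal globally hyperbolic development. For the Einstein equations it is unique \cite{CBG}. For quasilinear wave equations on a fixed background it need not be. Eperon, Reall and Sbierski \cite{ERS} found smooth data with two developments that take different values at the same point. To exclude this one has to control the solution on the whole development, long after the first singularity.

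\begin{theorem}[A rough statement of the main result]
All sufficiently small smooth data supported in the unit ball have a unique maximal globally hyperbolic development. On its future part $|\pa\phi|\les\ep/t$, where $\ep$ is the size of the data, and the solution is uniformly smooth after an explicit contact transformation. Each point of the future boundary is either a shock point or lies on a null geodesic in the boundary that issues from a shock point.
\end{theorem}

The precise statements are Theorems \ref{main}--\ref{euler}. We make three remarks.
\begin{enumerate}
\item The data fill a whole neighbourhood of zero. Shocks may be degenerate, and there may be infinitely many of them.
\item The interior is included. The trivial solution is stable at the level of $\pa\phi$ wherever the classical solution is determined. Once a shock forms, that region lies below a Lipschitz graph $t=t_+(x)$.
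\item We do not treat vorticity, metrics depending on $\phi$ itself, or data with tails. We make no claim on the regularity of the set of shock points beyond its being a closed subset of this graph.
\end{enumerate}

\subsection{Review of history and inspiration}
John \cite{J} showed that small solutions can blow up. They exist almost globally \cite{JK}, and globally under the null condition \cite{C86,K86}. John and H\"ormander bounded the lifespan from below in terms of the radiation field; see \cite{H}. Alinhac \cite{A} proved that this bound is sharp under a non-degeneracy condition, and described the first singular point.

Christodoulou \cite{C07} removed the non-degeneracy condition for relativistic fluids and constructed a large part of a maximal development in a region next to the wave front. His method was carried to non-relativistic fluids in \cite{CM} and to general scalar equations in \cite{S}. Wang \cite{W2} constructed global rarefactive flows in such a region. Klainerman, Wang, Yang and Yu \cite{KWYY} recently proved that shock formation is inevitable for small compactly supported irrotational perturbations of a constant state. Localized portions of the boundary of a maximal development, allowing vorticity, were constructed under convexity assumptions in \cite{AS,SV}.

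The closest earlier work is that of Abbrescia, Speck and Yu \cite{ASY}. They obtained the first existence and uniqueness theorem for an entire maximal development with shocks in several dimensions. It concerns spherically symmetric Euler flows, for an open set of data with a $1/r$ tail of a given sign. To our knowledge, no such theorem was known without symmetry.

Several ingredients of our proof come from earlier work. Shifting the retarded time by a multiple of the amplitude is Whitham's nonlinearization \cite{Wh}, and unfolding a shock by a singular change of variables is the idea of \cite{A}. Grava, Klein and Eggers \cite{GKE} applied this shift to the dispersionless KP equation and observed numerically that the new unknown stays smooth at the shock. The coercive spacetime integral produced by compression is due to Christodoulou \cite{C07}. We also use Klainerman's vector fields and the conformal energy on hyperboloids, for which see \cite{MH}. Lemma \ref{glue} is a version of the uniqueness theorem for subluminal equations in \cite{ERS}.

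\subsection{Strategy of the proofs}
A model for \eqref{eq} in the wave zone is
\[
2F_{u\sigma}+2F_uF_{uu}=e^{-\sigma}F_{\theta\theta},
\]
where $u=t-r$, $\sigma=\log t$ and $\theta$ is an angle. Put $u=q+\sigma F_u$ and $V=F-\frac12\sigma F_u^2$. Then $V_q=F_u$, and
\[
2V_{q\sigma}=e^{-\sigma}\big(V_{\theta\theta}+\sigma(V_{qq}V_{\theta\theta}-V_{q\theta}^2)\big).
\]
The Burgers term has disappeared. The Jacobian $\mu=1+\sigma V_{qq}$ vanishes at a shock, but it occurs in no denominator. Since this is a single second order equation, differentiating it loses no derivative.

The linearized operator degenerates in the angular directions at $\mu=0$. However, $\mu$ decreases along the outgoing direction wherever it is small. A multiplier with a large outgoing component therefore controls the angular derivatives in a spacetime integral which has no factor of $\mu$. This integral absorbs the commutators at every order.

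We carry this out for \eqref{eq} in the whole forward cone. Our energy current is causal, so the estimate holds on the past of any point of any development. Such a past can be very thin near a shock. It still contains a cusp, on which a Sobolev inequality gives a weak decay estimate. Integration along the outgoing direction then recovers the sharp one. Once $\pa\phi$ is known to stay small, uniqueness and the description of the boundary follow by causal arguments.

\subsection{Structure of the paper}
Section \ref{setup} states the results. Section \ref{prel} collects facts on developments and derives the transformed equation. Section \ref{est} proves the a priori estimates. Section \ref{proofs} proves Theorems \ref{main}--\ref{shape}, and Section \ref{fluid} treats fluids.

\section{Set-up and main results}\label{setup}

We take $\Sigma=\{t=2\}$ and write $r=|x|$, $\omega=x/r$. The data are smooth, supported in $\{r\le1\}$, and satisfy
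\[
\|\phi_0\|_{H^{20}}+\|\phi_1\|_{H^{19}}\le\ep .
\]
Unless stated otherwise, constants depend only on $g$. Let $\cC=\{t\ge2,\ r\le t-1\}$.

A \emph{development} of the data on an open set $\Sigma'\subset\Sigma$ is a smooth solution $\phi$ of \eqref{eq} on an open set $\cU\subset\R^{3+1}$ with $\cU\cap\Sigma=\Sigma'$, such that $(\cU,g(\pa\phi))$ is time-oriented and every inextendible timelike curve in $\cU$ meets $\Sigma'$ exactly once. If $\Sigma'$ is not mentioned, then $\Sigma'=\Sigma$. We write $\cU^+$ for the causal future of $\Sigma'$ in $\cU$.

Let $p=\pa_t\phi(t,x)$. We define a new time $\tau$ and a new unknown $\psi(\tau,x)$ by
\begin{equation}\label{trans}
t=\tau+k(\tau,x)\,p,\qquad \psi=\phi-\tfrac12k(\tau,x)\,p^2,\qquad k=\tau\log(\tau/2)\,\Gamma(x/\tau).
\end{equation}
If $(t,x)\in\cC$ and $t|p|$ is small, then $|kp|/t$ and $|k_\tau p|$ are small for $\tau\in[t/2,2t]$. Hence the first equation has a unique solution $\tau$ in this interval, which is smooth in $(t,x,p)$. Where $p=0$ we take $\tau=t$. Note that $\tau=t$ on $\Sigma$. We set
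\[
\mu=(\pa_t\tau)^{-1},\qquad S=\tau\pa_\tau+x^i\pa_i,\qquad H_i=\tau\pa_i+x^i\pa_\tau,
\]
and $Z^I=S^{I_0}H_1^{I_1}H_2^{I_2}H_3^{I_3}$. Derivatives of $\phi$ refer to the coordinates $(t,x)$. Derivatives of $\psi$, $p$, $k$, and these vector fields, refer to $(\tau,x)$.

\begin{theorem}\label{main}
There is $\ep_0>0$ such that the following holds for $\ep\le\ep_0$.
\begin{enumerate}
\item There is a development $(\cM,\phi)$ of which every development is a restriction. It has the form $\cM=\{t_-(x)<t<t_+(x)\}$, where each of $t_\pm$ is either Lipschitz or identically infinite.
\item On $\cM^+$ we have $|\pa\phi|\le C\ep/t$, and $\phi=0$ outside $\cC$. The map $(t,x)\mapsto(\tau,x)$ is a diffeomorphism of $\cM^+$ onto its image. On $\cM^+\cap\cC$,
\begin{equation}\label{mainest}
|Z^I\psi|\le C_I\,(1-r^2/\tau^2)\qquad\text{for every }I.
\end{equation}
Here $C_I$ depends on the data, and $C_I\le C\ep$ for $|I|\le10$.
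\item On $\cM^+$ we have $|\pa^2\phi|\le C\ep/(\mu t)$. Where $\mu\le\frac12$, we have $|\pa_t^2\phi|\ge c/(\mu\,t\log t)$ with $c>0$.
\end{enumerate}
\end{theorem}

The same statements hold to the past, by the reflection $t\mapsto4-t$. If $t_+$ is finite, we divide its graph into the closed set of \emph{shock points}
\[
\cB=\Big\{P=(t_+(x),x):\ \liminf_{\cM\ni Q\to P}\mu(Q)=0\Big\}
\]
and the remainder $\cH$, the \emph{Cauchy horizon}.

\begin{theorem}\label{bdry}
Let $\ep\le\ep_0$ and let $t_+$ be finite. Then $\cB\ne\emptyset$, and $\pa_t^2\phi$ is unbounded near each point of $\cB$. Near each point $P\in\cH$, $\phi$ extends as a smooth function. Moreover, $P$ is the future endpoint of a null geodesic which lies in $\cH$ and converges in the past to a point of $\cB$.
\end{theorem}

Next let $(\phi_0,\phi_1)=\ep(f_0,f_1)$ with $(f_0,f_1)$ fixed. Let $\phi_{\rm lin}$ be the free wave with data $(f_0,f_1)$. Its radiation field
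\[
F(q,\omega)=\lim_{r\to\infty}r\phi_{\rm lin}(r+q,r\omega)
\]
is smooth and supported in $1\le q\le3$. For $\sigma>0$ define
\[
q_*(\sigma,\omega)=\inf\{q:\ 1+\sigma\Gamma(\omega)F_{qq}(q,\omega)\le0\}\in(1,\infty].
\]
This function is monotone in $\sigma$, so for each $\omega$ it has at most countably many discontinuities.

\begin{theorem}\label{shape}
If $q_*(\cdot,\omega)$ is continuous at $\sigma$, then
\[
\lim_{\ep\to0}\Big(t_+\big(e^{\sigma/\ep}\omega\big)-e^{\sigma/\ep}\Big)=q_*+\sigma\Gamma(\omega)F_q(q_*,\omega),\qquad q_*=q_*(\sigma,\omega).
\]
The right side is read as $+\infty$ when $q_*=\infty$.
\end{theorem}

Finally, consider the compressible Euler equations
\begin{equation}\label{E}
\pa_t\rho+\dv(\rho v)=0,\qquad \pa_tv+v\cdot\nabla v+\rho^{-1}\nabla\mathsf P(\rho)=0,
\end{equation}
where $\mathsf P$ is smooth and $\mathsf P'>0$ on $(0,\infty)$. We fix $\bar\rho>0$ and choose units with $\mathsf P'(\bar\rho)=1$. Developments of \eqref{E} are defined as above, with $\rho>0$ and with the inverse acoustical metric
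\begin{equation}\label{acoustic}
-(\pa_t+v\cdot\nabla)\otimes(\pa_t+v\cdot\nabla)+\mathsf P'(\rho)\,\pa_i\otimes\pa_i .
\end{equation}

\begin{theorem}\label{euler}
Let $(\rho_0-\bar\rho,v_0)$ be smooth and supported in the unit ball, with $\operatorname{curl}v_0=0$ and with $H^{19}$ norm $\ep$ sufficiently small. Then \eqref{E} has a development of which every development is a restriction. On its future part $|\rho-\bar\rho|+|v|\les\ep/t$. The conclusions of Theorems \ref{main} and \ref{bdry} hold for the velocity potential.
\end{theorem}

\section{Preliminary results}\label{prel}

\subsection{Developments}
For a development $\cU$ and $P\in\cU^+$, let $\cD(P)$ be the intersection of the causal past of $P$ with $\cU^+$. We use standard facts of causality theory \cite[Chapter 14]{ON}: $\cD(P)$ is compact, the causal relation is closed, the chronological relation is open, and a causal past lies in the closure of the chronological past. They imply the following.
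\begin{itemize}
\item[(C1)] An open set containing $\cD(P)$ contains $\cD(P')$ for all $P'\in\cU^+$ near $P$.
\item[(C2)] If $P_n\to P$ in $\cU^+$, a closed set containing every $\cD(P_n)$ contains $\cD(P)$.
\end{itemize}
By compactness, a past-directed causal curve from $P$ cannot reach $\pa\cU$ before it reaches $\Sigma$.

Until Section \ref{remove}, we replace $g$ by $m+\chi(g-m)$, where $\chi$ is a cutoff equal to $1$ on a ball $\{|\pa\phi|\le\delta_0\}$. We choose its support so small that $|g^{\alpha\beta}-m^{\alpha\beta}|\le10^{-2}$ on all of $\R^4$. Then $t$ increases along future causal curves, and these have speed at most $2$. Curves of speed at most $\frac12$ are timelike, and $g^{ij}\ge\frac9{10}\delta^{ij}$.

For small $\ep$, the local theory \cite[Chapter 6]{H} gives a smooth solution on $\{|t-2|\le3\}$ with $\|\phi\|_{C^{18}}\les\ep$.

\begin{lemma}\label{glue}
For the truncated equation, any two developments of the data on open subsets of $\Sigma$ agree on the intersection of their domains. The union $\cM$ of all developments is a development of the form stated in Theorem \ref{main}(1), and $\phi=0$ on $\cM^+\setminus\cC$.
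\end{lemma}

\begin{proof}
If $P=(t,x)\in\cU^+$, then
\begin{equation}\label{cone}
\{(t',x'):\ 2\le t'\le t-2|x'-x|\}\subset\cD(P).
\end{equation}
Let $P\in\cU_1^+\cap\cU_2^+$. The vertical segment from $\Sigma$ to $P$ lies in both domains. Let $A$ be the set of its points $Q$ with $\cD_1(Q)\subset\cU_2$. It contains the point on $\Sigma$ and is open by (C1).

Let $Q\in A$. Near $\cD_1(Q)$, the difference of the two solutions satisfies a homogeneous linear wave equation for the first metric, with zero data. So it vanishes on $\cD_1(Q)$ together with its gradient. It follows that $\cD_1(Q)\subset\cD_2(Q)\subset\cD_2(P)$. The last set is a compact subset of $\cU_2$, so $A$ is closed by (C2). Hence $P\in A$, and the solutions agree at $P$. The past is treated in the same way.

An inextendible timelike curve in $\cM$ contains an inextendible timelike curve of some development. So it meets $\Sigma$, and only once because $t$ is monotone. The form of $\cM$ follows from \eqref{cone}. The last claim follows by comparison with the zero solution on $\{r>1+|t-2|\}$.
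\end{proof}

By \eqref{cone}, each $\cD(P)$ is bounded by $\Sigma$ and a Lipschitz graph. Since past causal curves do not leave $\cD(P)$ through this graph, every future causal vector field has nonnegative outward flux through it.

\subsection{Simple facts of vector fields}
We work in $\cC=\{\tau\ge2,\ r\le\tau-1\}$. Put
\[
y=\frac x\tau,\qquad q=\tau-r,\qquad s=\sqrt{\tau^2-r^2},\qquad a=\frac{s^2}\tau,\qquad b=\frac1{1-|y|^2}.
\]
Then $ab=\tau$, $b\ge1$, $1\le q\le a\le2q$ and $\tau^{1/2}\le s\le\tau$. Define
\[
T=a\pa_\tau=S-y^iH_i,\qquad L=2S-T,\qquad K=\tau L=(\tau^2+r^2)\pa_\tau+2\tau x^i\pa_i .
\]
The letter $Z$ stands for any of $S,H_1,H_2,H_3$. These fields form a frame, and components of tensors refer to this frame. We have
\begin{gather*}
S\tau=\tau,\quad Sy=0,\quad H_i\tau=\tau y_i,\quad H_iy_j=\delta_{ij}-y_iy_j,\\
Ss=Ts=Ls=s,\quad H_is=0,\quad L\tau=(1+|y|^2)\tau,\quad Ly=y/b .
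\end{gather*}
Thus $Z\log a$, $Z\log b$ and $Z\log\tau$ are polynomials in $y$. Also $[S,H_i]=0$, $[H_i,H_j]=y_iH_j-y_jH_i$, and
\begin{equation}\label{comm}
[K,T]=-aL,\qquad [K,H_i]=-\tau y_iL-aH_i .
\end{equation}

Let $G_0=-m^{\alpha\beta}\pa_\alpha\otimes\pa_\beta$ and $X\odot Y=\frac12(X\otimes Y+Y\otimes X)$. Direct calculation gives
\begin{align}
\tau^2G_0&=b\,T\odot L-H_i\otimes H_i,\label{G0}\\
-\tau^2\Box f&=L(\tau f_\tau)+(S+T)f-H_iH_if.\label{box}
\end{align}
We have $\Box s^{-2}=0$ and $\dv K=8\tau$, where $\dv$ is the divergence for $d\tau\,dx$. Finally,
\begin{equation}\label{conf}
(\Lie_K+8\tau)(s^{-4}G_0)=0,\qquad (K+8\tau)(s^{-4}\tau^{-2})=2a\,s^{-4}\tau^{-2}.
\end{equation}

\subsection{The transformed equation}
Suppose that \eqref{trans} is defined and $\mu>0$. Write $\Phi_\alpha=\pa_\alpha\phi$, regarded as a function of $(\tau,x)$, and $\vartheta=d(kp)$. Then $dt=d\tau+\vartheta$ and $\mu=1+\vartheta_0$. Differentiation of \eqref{trans} gives
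\begin{equation}\label{Phi}
\Phi_\alpha=\pa_\alpha\psi-\tfrac12p^2\pa_\alpha k,\qquad
p=\frac{2\psi_\tau}{1+\sqrt{1+2k_\tau\psi_\tau}} .
\end{equation}
So $p$ and $\Phi$ involve only first derivatives of $\psi$.

The coordinate vector fields of $(t,x)$ are $\pa_\beta-\mu^{-1}\vartheta_\beta\pa_\tau$. Hence, with $\{A,B\}_\beta=A_\tau\pa_\beta B-B_\tau\pa_\beta A$,
\begin{equation}\label{hess}
\mu\,\pa_\alpha\pa_\beta\phi=\pa_\beta\Phi_\alpha+\{kp,\Phi_\alpha\}_\beta .
\end{equation}
Equation \eqref{eq} becomes the second order equation
\begin{equation}\label{F}
\mathcal F[\psi]:=g^{\alpha\beta}(\Phi)\big(\pa_\beta\Phi_\alpha+\{kp,\Phi_\alpha\}_\beta\big)=0 .
\end{equation}

We use $\jj=(bZ^I\psi)_{|I|\le2}$ as coordinates for the $2$-jet of $\psi$. Fix a small $c_0>0$. A smooth function $e(\tau,x,\jj)$ on $\cC\times\{|\jj|\le c_0\}$ is of class $\cO_d$ if every derivative $Z^I\pa_\jj^\gamma e$ is bounded by $C\tau^{-d}\log^N\tau$, with $C$ and $N$ depending on the derivative. Here $Z$ acts at fixed $\jj$. In what follows $N$ may increase from line to line.

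\begin{lemma}\label{structure}
We have $\mathcal F[\psi]=\Box\psi+\tau^{-3}\cR(\tau,x,\jj)$, where $\cR\in\cO_0$ vanishes to second order at $\jj=0$.
\end{lemma}

\begin{proof}
Put $\bar\pa_0=0$ and $\bar\pa_i=\tau^{-1}H_i$. With $\xi=(1,-y)$,
\[
\pa_\alpha=\xi_\alpha\pa_\tau+\bar\pa_\alpha,\qquad \{A,B\}_\beta=A_\tau\bar\pa_\beta B-B_\tau\bar\pa_\beta A .
\]
Note that $a^{-1}\in\cO_0$, $a\in\cO_{-1}$, $\pa y\in\cO_1$ and $\pa^lk\in\cO_{l-1}$. If $e\in a^l\cO_d$ depends only on the $1$-jet, its total derivatives satisfy
\[
\pa_\tau e\in a^{l-1}\cO_d,\qquad \bar\pa e\in a^l\cO_{d+1}.
\]
Since $\psi_\tau=\tau^{-1}bT\psi$ and $\bar\pa_i\psi=a\tau^{-2}bH_i\psi$, \eqref{Phi} gives
\begin{gather*}
p\in\cO_1,\qquad kp\in\cO_0,\qquad pp_\tau\in a^{-1}\cO_2,\\
\Phi_\alpha-\xi_\alpha p\in a\cO_2,\qquad \pa_\beta\Phi_\alpha-\xi_\alpha\xi_\beta p_\tau\in\cO_2 .
\end{gather*}

We now compute modulo $\cO_3$. Since $\{kp,\Phi_\alpha\}_\beta\in a^{-1}\cO_2$, its product with $g-m\in\cO_1$ can be dropped. Next, $g^{\alpha\beta}-m^{\alpha\beta}-g^{\alpha\beta\gamma}\xi_\gamma p\in a\cO_2$ and $p_\tau\in a^{-1}\cO_1$. Therefore
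\begin{equation}\label{s1}
(g^{\alpha\beta}-m^{\alpha\beta})\pa_\beta\Phi_\alpha\equiv-2\Gamma(y)\,pp_\tau .
\end{equation}
By \eqref{Phi} and $m^{\alpha\beta}\xi_\alpha\pa_\beta k=-\tau^{-1}Sk$,
\begin{equation}\label{s2}
m^{\alpha\beta}\pa_\beta\Phi_\alpha\equiv\Box\psi+\tau^{-1}(Sk)\,pp_\tau .
\end{equation}
Finally, $\{kp,\Phi_i+y_ip\}_i\in\cO_3$ and $\{p,p\}_i=0$. Hence
\begin{align}
\{kp,\Phi_i\}_i&\equiv-kp\{p,y_i\}_i-y_ip\{k,p\}_i-p^2\{k,y_i\}_i\notag\\
&\equiv pp_\tau\,(y_i\bar\pa_ik-k\bar\pa_iy_i)\notag\\
&=\tau^{-1}pp_\tau\,(Sk-ak_\tau-2k-k/b)\equiv\tau^{-1}(Sk-2k)\,pp_\tau .\label{s3}
\end{align}
The last step uses $ak_\tau,\ k/b\in a\cO_0$. Since $Sk-k=\tau\Gamma(y)$, the multiples of $pp_\tau$ in \eqref{s1}--\eqref{s3} cancel. The remainder vanishes to second order because $\Box$ is the linearization of $\mathcal F$ at zero.
\end{proof}

Let $G$ be the symmetric tensor $-\pa\mathcal F/\pa(\pa^2\psi)$, evaluated on the solution.

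\begin{lemma}\label{symbol}
As tensors, $G=-\mu g^{-1}$, where $g^{-1}$ is the inverse metric in \eqref{eq}. There is a unique vector field $\tL$ such that
\begin{equation}\label{G}
\tau^2G=b\,T\odot\tL-\mu g^{ij}H_i\otimes H_j .
\end{equation}
If $\alpha\ge0$ and $b|Y|^2\le\alpha\mu$, then $\tL+\alpha T+Y^iH_i$ is future causal or zero.
\end{lemma}

\begin{proof}
Write $\mathcal F=\mu g^{\alpha\beta}M_{\alpha\beta}$, where $M$ is the function of the $2$-jet of $\psi$ defined by
\[
d\Phi_\alpha=M_{\alpha0}(d\tau+\vartheta)+M_{\alpha i}\,dx^i .
\]
On the solution, $M=\pa^2\phi$. Vary $\pa^2\psi$ in the direction $\zeta\otimes\zeta$, and put $\kappa=\zeta_0/(1+pk_\tau)$. By \eqref{Phi}, the variations of $dp$, $d\Phi_\alpha$ and $\vartheta$ are $\kappa\zeta$, $(\zeta_\alpha-\kappa p\pa_\alpha k)\zeta$ and $\kappa k\zeta$. Thus
\[
\dot M_{\alpha0}\,dt+\dot M_{\alpha i}\,dx^i=(\zeta_\alpha-\kappa p\pa_\alpha k-\kappa kM_{\alpha0})\,\zeta .
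\]
Now $M_{\alpha0}=M_{0\alpha}=\pa_\alpha p-\mu^{-1}\vartheta_\alpha p_\tau$ and $\mu-kp_\tau=1+pk_\tau$. So the bracket equals $\zeta'_\alpha=\zeta_\alpha-\mu^{-1}\zeta_0\vartheta_\alpha$. These are the components of $\zeta$ in the coordinates $(t,x)$, and hence $\dot M=\zeta'\otimes\zeta'$. Since $g^{\alpha\beta}M_{\alpha\beta}=0$, the variation of $\mathcal F$ is $\mu g^{\alpha\beta}\zeta'_\alpha\zeta'_\beta$. This proves the first claim.

If $\zeta(T)=0$, then $\zeta'=\zeta$ and $\tau^2G(\zeta,\zeta)=-\mu g^{ij}\zeta(H_i)\zeta(H_j)$. This gives \eqref{G}.

The field $T=a\mu\pa_t$ is future timelike. For a causal covector $\zeta$ with $\zeta(T)>0$, \eqref{G} yields
\[
b\,\zeta(T)\zeta(\tL)\ge\tfrac12\mu|\zeta(H)|^2 .
\]
Therefore $\zeta(\tL)+\alpha\zeta(T)\ge(2\alpha\mu/b)^{1/2}|\zeta(H)|\ge|Y^i\zeta(H_i)|$. The last claim follows by duality of the cones.
\end{proof}

\section{Energy and decay estimates}\label{est}

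\subsection{Bootstrap assumptions}
Let $\ep_1>0$ be a small constant, depending only on $g$. Fix $P\in\cM^+$ and assume that on $\cD(P)\cap\cC$
\begin{equation}\label{BA}\tag{BA}
|p|\le\ep_1/t,\qquad \pa_t\tau>0,\qquad |Z^I\psi|\le\ep_1b^{-1}\quad(|I|\le10).
\end{equation}
The map $(t,x)\mapsto(\tau,x)$ is the identity on $\Sigma$ and outside $\cC$, and it is increasing on vertical segments. So it is a diffeomorphism near $\cD(P)$, and it maps $\cD(P)\cap\cC$ onto a compact set $\cD\subset\cC$. No constant below depends on $P$ or on a lower bound for $\mu$. Put
\[
\ee=\ep_1a^{-1}\log^N\tau,\qquad \Theta=\tau\psi_{\tau\tau}.
\]

\begin{lemma}\label{coeff}
Write $\tL=L+b^{-1}\Lambda$ and $G=G_0+\tau^{-2}E$, so that
\begin{equation}\label{Edef}
E=T\odot\Lambda-(\mu g^{ij}-\delta^{ij})H_i\otimes H_j .
\end{equation}
On $\cD$, the components of $E$ and $\Lambda$, the functions $b(g^{ij}-\delta^{ij})$, and their first $Z$-derivatives are $O(\ee)$. Moreover,
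\begin{gather}
\mu=1+\Gamma(y)\Theta\log(\tau/2)+O(\ep_1\tau^{-1/2}),\qquad |L\Theta|\les\ep_1\tau^{-1/2},\label{mu1}\\
|\mu-1|+|Z\mu|\les\ep_1\log\tau,\qquad |L\mu|\les\ep_1,\label{mu2}\\
L\mu\le-\frac1{4\log\tau}\quad\text{where }\mu\le\tfrac12 .\label{mu3}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{structure}, the components of $E$ are $\tau^{-1}b=a^{-1}$ times first derivatives of $\cR$ in $\jj$. These vanish at $\jj=0$, as does $g-m\in\cO_1$. This proves the first statement.

Next, $\mu=1+\pa_\tau(kp)$ differs from $1+\Gamma(y)\Theta\log(\tau/2)$ by an element of $\cO_1$ which vanishes at $\jj=0$. Also $|\Theta|+|Z\Theta|\les\ep_1/a$. Apply \eqref{box} to $f=\psi_\tau$. Since $|Z^I\psi_\tau|\les\ep_1/\tau$ for $|I|\le2$, and $\Box\psi_\tau=-\pa_\tau(\tau^{-3}\cR)$, we obtain the bound for $L\Theta$. Using $Ly=y/b$, we find
\[
L\mu=(1+|y|^2)\Gamma(y)\Theta+O(\ep_1\tau^{-1/2}).
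\]
This gives \eqref{mu1} and \eqref{mu2}. If $\mu\le\frac12$, then \eqref{mu1} forces $\Gamma\Theta\le-(3\log\tau)^{-1}$, and \eqref{mu3} follows.
\end{proof}

In particular, everywhere on $\cD$,
\begin{equation}\label{key}
\mu-L\mu\ge\frac1{4\log\tau},\qquad \tL\log s=1+O(\ep_1),\qquad \tL\log\tau\ge\tfrac12 .
\end{equation}

\subsection{The energy inequality}
Let $\cP f=\tau^2\dv(G\,df)$. Since $\dv Z$ is constant, Lemma \ref{coeff} gives
\begin{equation}\label{P}
\cP f=-\tau^2\Box f+E^{AB}Z_AZ_Bf+O(\ee)|Zf| ,
\end{equation}
where $Z_A$ runs over the frame. We use the notation
\begin{gather*}
B=s^{1/2},\qquad \ell f=s^{-2}\tL(s^2f),\qquad [f]=|f|+|Tf|+|Hf|,\\
\sX[f]^2=b\big(f^2+(Tf)^2+B(\ell f)^2\big),\qquad \sY[f]^2=\frac{B}{\log\tau}|Hf|^2 .
\end{gather*}
Neither $\sX$ nor $\sY$ contains a factor of $\mu$. We have $\tau^{1/4}\le B\le\tau^{1/2}$ and
\begin{equation}\label{XY}
[f]\les b^{-1/2}\sX+(\log\tau/B)^{1/2}\sY .
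\end{equation}
For a parameter $\lambda\ge0$, define the weights
\[
w=s^{-1/10}\exp(\lambda s^{-1/10}),\qquad \nu=-\frac{s\,w'(s)}w=\frac{1+\lambda s^{-1/10}}{10},\qquad W=\frac w{a\tau^2}.
\]

\begin{proposition}\label{energy}
Let $f$ be smooth near $\cD(P)$ and vanish outside $\cC$. If $\ep_1$ is small, independently of $\lambda$, then
\begin{multline*}
\int_\cD W(\nu\sX^2+\sY^2)\,d\tau dx\\
\le C\int_\cD W\Big(\frac Bb\Big)^{1/2}\sX\,|\cP f|\,d\tau dx+C_\lambda\sup_{\cD\cap\Sigma}[f]^2 .
\end{multline*}
The constant $C$ is independent of $\lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1. The currents.} For a symmetric tensor $G'$, a function $\varphi$ and a vector field $X$, set
\[
\mathbb J_{G'}[\varphi,X]=X\varphi\;G'd\varphi-\tfrac12G'(d\varphi,d\varphi)X .
\]
Then
\begin{equation}\label{divJ}
\dv\mathbb J_{G'}[\varphi,X]=X\varphi\,\dv(G'd\varphi)-\tfrac12\big((\Lie_X+\dv X)G'\big)(d\varphi,d\varphi).
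\end{equation}
We use the two currents
\[
J_1=w\,\mathbb J_G[f,\pa_\tau],\qquad J_2=w\,s^{-3/2}\,\mathbb J_{s^{-4}G}[s^2f,\tau\tL].
\]
By Lemma \ref{symbol} and the dominant energy property, both are future causal or zero. They vanish outside $\cC$. The divergence theorem gives
\begin{equation}\label{flux}
-\int_\cD\dv(J_1+J_2)\le C_\lambda\sup_{\cD\cap\Sigma}[f]^2 .
\end{equation}
Write $h[\varphi]=g^{ij}H_i\varphi H_j\varphi$. From \eqref{G}, $H_is=0$ and $Ts=s$, we get
\begin{align*}
2\tau^2\,\mathbb J_G[\varphi,T]\log s&=b(T\varphi)^2\,\tL\log s+\mu h[\varphi],\\
2\tau^2\,\mathbb J_G[\varphi,\tL]\log s&=b(\tL\varphi)^2+\mu h[\varphi]\,\tL\log s .
\end{align*}
These identities give the terms in which the weights are differentiated.

\emph{Step 2. The first current.} We have $\Lie_{\pa_\tau}G=\Lie_{a^{-1}T}(\tau^{-2}E)$, whose components are $O(\ee a^{-1}\tau^{-2})$. Hence
\begin{equation}\label{J1}
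W^{-1}\dv J_1\le Tf\,\cP f-\tfrac14\nu b(Tf)^2+C\ee[f]^2 .
\end{equation}

\emph{Step 3. The second current.} By \eqref{P} and $\Box s^{-2}=0$,
\[
\tau^2s^2\dv\big(s^{-4}G\,d(s^2f)\big)=\cP f-s^2f\,\cP s^{-2}=\cP f+O(\ee)f .
\]
Note that $\tau\tL=K+a\Lambda$. Put
\[
\pi=\tau s^4\big(\Lie_{\tau\tL}+\dv(\tau\tL)\big)(s^{-4}G).
\]
Call a tensor \emph{negligible} if it is a sum of terms
\[
O(\ee)\,T\odot Z,\qquad O(\ee)\,L\odot Z,\qquad O(\ee b^{-1})\,Z\odot Z' .
\]
By \eqref{conf}, the contribution of $K$ to $\pi$ is $\tau^{-1}\Lie_KE+2b^{-1}E$. By \eqref{Edef}, \eqref{comm} and Lemma \ref{coeff}, this equals $-(L\mu)H_i\otimes H_i$ plus a negligible tensor.

The contribution of $a\Lambda$ is negligible. Indeed, it carries the factor $\tau^{-1}a\,O(\ee)=O(\ee b^{-1})$. The only term of $\tau^2G$ whose coefficient is not $O(\log^N\tau)$ is $b\,T\odot L$, and each term in a Lie derivative of $T\odot L$ retains a factor $T$ or $L$.

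We evaluate $\pi$ on $\zeta=s^{-2}d(s^2f)$. Here
\[
\zeta(H_i)=H_if,\qquad \zeta(T)=Tf+2f,\qquad \zeta(L)=\ell f+O(\ee b^{-1})[f].
\]
The logarithmic derivative of $ws^{-3/2}$ in $\log s$ is $-(\nu+\frac32)$. So \eqref{divJ} yields
\begin{align}
(WB)^{-1}\dv J_2&=\ell f\,(\cP f+O(\ee)f)-\tfrac12\pi(\zeta,\zeta)\notag\\
&\quad-\tfrac12(\nu+\tfrac32)\big(b(\ell f)^2+\mu h[f]\,\tL\log s\big)\notag\\
&\le\ell f\,\cP f-\tfrac12\nu b(\ell f)^2-\tfrac12(\mu-L\mu)|Hf|^2\notag\\
&\quad+C\ee\big(|f|+|Tf|+|\ell f|+b^{-1}|Hf|\big)[f].\label{J2}
\end{align}

\emph{Step 4. Absorption.} By \eqref{XY}, the error in \eqref{J1} and $B$ times the error in \eqref{J2} are bounded by
\[
C\ee\log\tau\,\Big(\frac1B+\frac Bb+\frac{B^{1/2}}{b^{1/2}}\Big)(\sX^2+\sY^2)\les\ep_1(\sX^2+\sY^2).
\]
Here we used $ab=\tau$, $ab^{1/2}\ge\tau^{1/2}$ and $\tau^{1/4}\le B\le\tau^{1/2}$. With \eqref{key}, we conclude that
\begin{align*}
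W^{-1}\dv(J_1+J_2)&\le2(B/b)^{1/2}\sX|\cP f|-\tfrac14\nu b\big((Tf)^2+B(\ell f)^2\big)\\
&\quad-\tfrac18\sY^2+C\ep_1(\sX^2+\sY^2).
\end{align*}

It remains to control $f$ itself. We have $Wb=w/(a^2\tau)$ and $q\le a\le2q$. The function $\nu w/\tau$ decreases along vertical lines. Each vertical segment of $\cD$ starts on $\Sigma$ or on $\{q=1\}$, where $f=0$. Hardy's inequality on these segments gives
\[
\int_\cD W\nu b\,f^2\le C\int_\cD W\nu b\,(Tf)^2+C_\lambda\sup_{\cD\cap\Sigma}[f]^2,
\]
with an absolute constant $C$. We insert the last two inequalities into \eqref{flux}. Since $\nu\ge\frac1{10}$, the term containing $\ep_1$ is absorbed.
\end{proof}

\subsection{Error estimates}
Let $n\ge16$. Assume \eqref{BA}, and assume that on $\cD$
\begin{equation}\label{Mn}
|Z^I\psi|\le A\,b^{-1}\qquad\text{for }|I|\le\lfloor n/2\rfloor+2,
\end{equation}
where $A$ need not be small. Let $d_n$ be the maximum of $|Z^I\psi|$ for $|I|\le n+1$ and $2\le\tau\le4$. By the local theory, $d_n<\infty$ and $d_{16}\les\ep$. In this subsection and the next, constants may depend on $n$ and $A$.

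\begin{proposition}\label{L2}
We have
\[
\sum_{|I|\le n}\int_\cD s^{-1/10}a^{-2}\tau^{-1}|Z^I\psi|^2\,d\tau dx\les d_n^2 .
\]
\end{proposition}

\begin{proof}
Apply $Z^I$ to $\Box\psi=-\tau^{-3}\cR$, using $\Box S=(S+2)\Box$ and $\Box H_i=H_i\Box$. By the chain rule, $\tau^2\Box Z^I\psi$ is a sum of terms
\[
\tau^{-1}e\cdot Z^{I_1}\jj\cdots Z^{I_l}\jj,\qquad e\in\cO_0,\quad |I_i|\ge1,\quad \textstyle\sum|I_i|\le|I| .
\]
If $l=0$, then $e$ vanishes at $\jj=0$. For $|I|\le n$, all but at most one of the factors $Z^{I_i}\jj$ are bounded by \eqref{Mn}. Since $\tau^{-1}b=a^{-1}$,
\begin{equation}\label{crude}
|\tau^2\Box Z^I\psi|\les a^{-1}\log^N\tau\sum_{|J|\le|I|+2}|Z^J\psi| .
\end{equation}
For $|I|\ge1$, the terms with $|I|+2$ derivatives of $\psi$ are $E^{AB}Z_AZ_BZ^I\psi$, up to reordering of the vector fields. They cancel in \eqref{P}. Thus
\[
|\cP Z^I\psi|\les a^{-1}\log^N\tau\sum_{|J|\le n}[Z^J\psi],\qquad|I|\le n .
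\]

Let $\sX^2$ and $\sY^2$ now denote the sums over $f=Z^I\psi$ with $|I|\le n$. By \eqref{XY}, with $C$ the constant of Proposition \ref{energy},
\[
C(B/b)^{1/2}\sX\sum_{|I|\le n}|\cP Z^I\psi|\le C'\tau^{-1/3}\sX(\sX+\sY)\le\tfrac12\sY^2+C''\tau^{-1/3}\sX^2 .
\]
Choose $\lambda=20C''$, so that $C''\tau^{-1/3}\le\nu/2$. We sum Proposition \ref{energy} over $I$ and absorb the source. All integrals are finite because $\cD$ is compact.
\end{proof}

\subsection{Decay estimates}

\begin{lemma}\label{weak}
On $\cD$ we have $|Z^I\psi|\les d_n\tau^{-1/6}$ for $|I|\le n-4$.
\end{lemma}

\begin{proof}
Fix $Q_0\in\cD$. A subscript $0$ denotes evaluation at $Q_0$. We may assume $\tau_0\ge4$.

Near $Q_0$ we use the coordinates $(\log\tau,y)$ if $|y_0|\le\frac12$. Otherwise we use $(\log\tau,\log b,\omega)$, with a standard chart for $\omega$. In the second case
\begin{gather*}
H_i\log\tau=y_i,\qquad H_i\log b=2y_i,\qquad H_i\omega_j=|y|^{-1}(\delta_{ij}-\omega_i\omega_j),\\
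S=\pa_{\log\tau},\qquad T=b^{-1}\pa_{\log\tau}-2(1-b^{-1})\pa_{\log b}.
\end{gather*}
Thus in both cases the following holds uniformly on a coordinate ball of fixed radius.
\begin{itemize}
\item The frame $(S,H_i)$ has bounded smooth coefficients and a determinant bounded away from zero.
\item The functions $a,b,s,\tau$ are comparable to their values at $Q_0$.
\item The coordinate measure is comparable to $a^{-1}\tau^{-3}d\tau dx$.
\item The first derivatives of the coefficients of $T$ and $L$ are $O(b^{-1})$. By Lemma \ref{coeff}, those of $\tL$ are $O(b^{-1/2})$ on $\cD$.
\end{itemize}

Put $\delta=(\log\tau_0)^{-2}$ and $z_*=c(\log\tau_0)^{-3}$, with $c$ small. For $\theta\in\R^3$ with $|\theta|\le1$, consider in these coordinates the curve
\[
\gamma_\theta(z)=Q_0-z\,(\tL+\delta T)_0-z^2b_0^{-1/2}\theta^i(H_i)_0,\qquad 0\le z\le z_* .
\]
We claim that it stays in $\cD$ as long as it stays in $\cC$. While it is in $\cD$,
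\[
-\dot\gamma_\theta=\tL+(\delta+O(z))T+O(zb^{-1/2})H .
\]
By \eqref{mu2}, $\frac d{dz}\mu=-L\mu+O(\ep_1/\log\tau_0)$ along the curve. By \eqref{mu3}, this is at least $(8\log\tau_0)^{-1}$ whenever $\mu\le\frac12$. As $\mu_0>0$, it follows that
\[
\mu(\gamma_\theta(z))\ge\frac z{8\log\tau_0}.
\]
For $z\le z_*$ we therefore have $Cz^2\le\frac12\delta\mu$. By Lemma \ref{symbol}, $-\dot\gamma_\theta-\frac14\delta T$ is future causal. So $\dot\gamma_\theta$ is past timelike. This is an open condition, and past timelike curves remain in $\cD(P)$. The claim follows by continuity.

Let $f=Z^I\psi$ and $\varphi(z)=f(\gamma_\theta(z))$. If the curve reaches $\{q=1\}$, then $\varphi$ vanishes there to infinite order, and we continue it by zero. Let $\chi$ be a cutoff at scale $z_*$, equal to $1$ near $0$ and to $0$ near $z_*$. Then $\varphi(0)=\frac16\int_0^{z_*}z^3(\chi\varphi)^{(4)}dz$, and so
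\[
|f(Q_0)|^2\les z_*^{-7}\sum_{j\le4}\int_0^{z_*}z^6|\varphi^{(j)}|^2\,dz .
\]
The vectors $(\tL+\delta T)_0$ and $(H_i)_0$ are uniformly independent, by \eqref{key} and $H_is=0$. Hence $(z,\theta)\mapsto\gamma_\theta(z)$ is injective for $z>0$, with Jacobian comparable to $z^6b_0^{-3/2}$. We average over $\theta$ and apply Proposition \ref{L2}. At $Q_0$ this gives
\[
|f|^2\les d_n^2\,\log^{21}\tau\;b^{3/2}\,s^{1/10}a\tau^{-2}\le d_n^2\,\tau^{-2/5}\log^{21}\tau .\qedhere
\]
\end{proof}

\begin{proposition}\label{sharp}
On $\cD$ we have $|Z^I\psi|\les d_nb^{-1}$ for $|I|\le n-6$.
\end{proposition}

\begin{proof}
Let $f=Z^I\psi$. Note that $(\tL-L)(\tau f_\tau)=b^{-1}\Lambda(bTf)$. So \eqref{box}, \eqref{crude} and Lemma \ref{weak} give
\[
|\tL(\tau f_\tau)|\les\log^N\tau\sum_{|J|\le n-4}|Z^J\psi|\les d_n\tau^{-1/8}.
\]
A past-directed integral curve of $\tL$ is causal. It stays in $\cD$ until it meets $\Sigma$ or $\{q=1\}$. Since $\tL\log\tau\ge\frac12$, integration along it yields $|f_\tau|\les d_n/\tau$.

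If $|y|\ge\frac12$, we integrate vertically from $\{q=1\}$ and obtain $|f|\les d_nq/r\les d_nb^{-1}$. If $|y|\le\frac12$, then $b\le\frac43$ and Lemma \ref{weak} suffices.
\end{proof}

\subsection{Boundedness theorem}

\begin{theorem}\label{bounded}
For small $\ep$, statements (2) and (3) of Theorem \ref{main} hold on the development $\cM$ of Lemma \ref{glue}.
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of $P\in\cM^+$ for which \eqref{BA} holds. It contains $\Sigma$. By \eqref{mu2}, \eqref{BA} implies $\pa_t\tau\ge(2+\log t)^{-1}$. With this bound in place of $\pa_t\tau>0$, all the conditions are closed. So $\mathcal A$ is closed by (C2).

For $P\in\mathcal A$, \eqref{Mn} holds with $n=16$ and $A=1$. Proposition \ref{sharp} and \eqref{Phi} give
\[
|Z^I\psi|\le C\ep b^{-1}\quad(|I|\le10),\qquad |\pa\phi|\le C\ep/t .
\]
If $C\ep<\ep_1$, all the inequalities in \eqref{BA} are strict. So $\mathcal A$ is open by (C1), and therefore $\mathcal A=\cM^+$.

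Suppose that \eqref{mainest} holds for $|I|\le n_0$, where $n_0\ge10$. Proposition \ref{sharp} with $n=2n_0-3$ gives it for $|I|\le2n_0-9$, and $2n_0-9>n_0$. This step requires no further smallness. Statement (2) follows by induction.

By \eqref{hess}, $|\mu\,\pa^2\phi|\les\ep/\tau$. If $\mu=1+kp_\tau+k_\tau p\le\frac12$, then $|kp_\tau|\ge\frac13$. Since $\pa_t^2\phi=p_\tau/\mu$ and $|k|\les t\log t$, we obtain (3).
\end{proof}

From now on Lemma \ref{coeff} holds on $\cM^+\cap\cC$ with $\ep_1$ replaced by $C\ep$.

\section{The maximal development}\label{proofs}

\subsection{Proof of Theorem \ref{main}}\label{remove}
By Theorem \ref{bounded} and its time reverse, $|\pa\phi|\le\delta_0/2$ on $\cM$ for small $\ep$. So $\cM$ is a development for the original metric.

Let $(\cU,\phi')$ be any development for the original metric. Let $\cU'$ consist of the points $P\in\cU^+$ with $|\pa\phi'|<\delta_0$ on $\cD(P)$, together with the analogous points in the past of $\Sigma$. This set contains $\Sigma$ and is open by (C1). It is preserved by moving towards $\Sigma$ along causal curves. Hence it is a development for the truncated equation.

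By Lemma \ref{glue}, $\cU'\subset\cM$ and $\phi'=\phi$ on $\cU'$. In particular $|\pa\phi'|\le\delta_0/2$ there, so $\cU'$ is closed in $\cU$ by (C2). Since $\cU$ is connected, $\cU'=\cU$. \qed

\subsection{Proof of Theorem \ref{bdry}}
For a boundary point $P=(t_+(x_0),x_0)$, put
\[
\cD_*(P)=\bigcup_{2\le t<t_+(x_0)}\cD(t,x_0).
\]
By \eqref{mainest} and the chain rule, all derivatives of $\phi$ are bounded on any subset of $\cM^+$ on which $t$ and $1/\mu$ are bounded.

\begin{proposition}\label{cont}
For every $P$ on the graph of $t_+$, we have $\inf_{\cD_*(P)}\mu=0$.
\end{proposition}

\begin{proof}
We use the truncated metric again. The union of $\cD_*(P)$ and $\{2\le t<3\}$ is a region $\{2\le t<\theta(x)\}$, where $\theta$ is Lipschitz by \eqref{cone}. Suppose that the infimum is positive. Then all derivatives of $\phi$ are bounded on this region.

By Stein's extension theorem \cite[Chapter VI]{St}, $\phi$ extends from this region to a smooth compactly supported function $\phi^*$ on the slab $\{2\le t\le t_+(x_0)+1\}$. The function $e=g^{\alpha\beta}(\pa\phi^*)\pa_\alpha\pa_\beta\phi^*$ vanishes for $t\le\theta(x)$, and we extend it by zero to $t<2$. Its translates $e_\delta(t,x)=e(t-\delta,x)$ vanish for $t\le\theta(x)+\delta$. They converge to $e$ in $C^\infty$ as $\delta\downarrow0$.

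By Cauchy stability around $\phi^*$, for small $\delta$ the equation
\[
g^{\alpha\beta}(\pa\phi')\pa_\alpha\pa_\beta\phi'=e_\delta
\]
has a smooth solution on the slab with data $(\phi_0,\phi_1)$. By linear uniqueness, as in Lemma \ref{glue}, $\phi'=\phi$ on $\{2\le t<\theta\}$.

Denote causal pasts for the metric of $\phi'$ by $\cD'$. For $Q$ vertically below $P$, the two metrics agree near $\cD(Q)$, so $\cD'(Q)=\cD(Q)$. By (C2), $\cD'(P)\subset\{t\le\theta\}$. By (C1), $\cD'(P')\subset\{t<\theta+\delta\}$ for some $P'$ vertically above $P$. Thus $\phi'$ solves \eqref{eq} in the chronological past of $P'$. Together with $\{|t-2|<1\}$, this past forms a development containing $P$. This contradicts $P\notin\cM$.
\end{proof}

Let $P$ be on the graph of $t_+$. By Proposition \ref{cont}, there are $Q_n\in\cD_*(P)$ with $\mu(Q_n)\to0$. We may assume that $Q_n\to Q$. Since $\mu$ is continuous and positive on $\cM^+$, we have $Q\in\cB$. So $\cB\neq\emptyset$. The blow-up at $\cB$ follows from Theorem \ref{main}(3).

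Near a point of $\cH$, all derivatives of $\phi$ are bounded on a Lipschitz domain. Hence $\phi$, and with it the metric, extends smoothly. The boundary is locally achronal for the extended metric. Otherwise some boundary point $R_1$ would lie in the local timelike past of another, hence in that of a point $R_2\in\cM$. The past timelike curve from $R_2$ to $R_1$ cannot leave $\cD(R_2)$, which is a contradiction.

Now let $P\in\cH$. Join $Q_n$ to $P$ by a causal curve in $\cD_*(P)\cup\{P\}$. These curves are uniformly Lipschitz, so a subsequence converges to a curve $\gamma\subset\overline{\cM}$ from $Q$ to $P$.

No point of $\gamma$ lies in $\cM$. Otherwise, for a point $R\in\cM$ slightly above it, the corresponding $Q_n$ would eventually lie in the compact set $\cD(R)$, on which $\mu$ is bounded below. Let $Q'$ be the last point of $\gamma$ in the closed set $\cB$. After $Q'$, the curve $\gamma$ lies in $\cH$, and it is causal as a limit of causal curves. A causal curve in a locally achronal set is a null geodesic, up to parametrization. \qed

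\subsection{Proof of Theorem \ref{shape}}
Constants may now depend on $\sigma$, on $(f_0,f_1)$ and on an upper bound for $q$. We first show that on $\cM^+$, for bounded $q$,
\begin{equation}\label{profile}
\Theta=\ep F_{qq}(q,\omega)+o(\ep),\qquad \tau p=\ep F_q(q,\omega)+o(\ep),
\end{equation}
uniformly as $\ep\to0$ and $\tau\to\infty$.

We have $Lq=q^2/\tau$ and $L\omega=0$. By Lemma \ref{coeff}, for large $\tau$,
\[
|\tL q|+|\tL\omega|+\ep^{-1}|\tL\Theta|\les\tau^{-1/2}.
\]
Follow $\tL$ backwards to a fixed large time $\tau_1$. Along the way $q$, $\omega$ and $\Theta/\ep$ change by $O(\tau_1^{-1/2})$. If the curve meets $\{q=1\}$ first, then $\Theta$ and $F_{qq}$ both vanish there. At time $\tau_1$, the local theory and the asymptotics of free waves \cite[Chapter 6]{H} give
\[
\ep^{-1}\Theta=\tau_1\pa_t^2\phi_{\rm lin}+O_{\tau_1}(\ep)=F_{qq}+O(\tau_1^{-1})+O_{\tau_1}(\ep).
\]
Letting $\ep\to0$ and then $\tau_1\to\infty$ proves the first formula in \eqref{profile}. The second follows by vertical integration and \eqref{Phi}. By \eqref{mu1}, if $\ep\log\tau$ is also bounded, then
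\begin{equation}\label{muas}
\mu=1+\ep\log\tau\;\Gamma(\omega)F_{qq}(q,\omega)+o(1).
\end{equation}

Fix $(\sigma,\omega)$ as in the theorem and put $x_\ep=e^{\sigma/\ep}\omega$. Let $q_\ep$ be the supremum of $q$ on the vertical segment of $\cM^+$ over $x_\ep$. We prove that $q_\ep\to q_*$.

Suppose that $q_*<\infty$. By continuity at $\sigma$, there are $q'>q_*$ arbitrarily close to $q_*$ with $1+\sigma\Gamma F_{qq}(q',\omega)<0$. Since $\mu>0$, \eqref{muas} forces $q_\ep\le q'$ for small $\ep$. Hence $\limsup q_\ep\le q_*$.

Suppose next that $q_\ep\le q_1<q_*$ along a sequence $\ep\to0$. As $|t-\tau|\les\ep\log t$, we have $t_+(x_\ep)\le|x_\ep|+C$. Let $P$ be the boundary point over $x_\ep$. Causal curves have speed at most $1+C\ep/t$. So each $(t,x)\in\cD_*(P)\cap\cC$ satisfies
\[
|x-x_\ep|\le|x_\ep|-t+C,\qquad\text{and hence}\qquad x\cdot\omega\ge t-C .
\]
On this set, therefore, $q\le C$ and $\ep\log\tau\le\sigma+o(1)$. For large $t$ we also have $|x/r-\omega|\les t^{-1/2}$.

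For large $\tau$, the covector $\zeta=d(q-\tau^{-1/2})$ has bounded components on this set, and
\[
G(\zeta,\zeta)\ge\tau^{-3/2}-C\ep\tau^{-2}\log^N\tau>0,\qquad \zeta(T)>0 .
\]
Thus $q-\tau^{-1/2}$ increases along future causal curves, which gives $q\le q_1+\tau^{-1/2}$.

Where $\ep\log\tau$ is below a small fixed constant, $\mu\ge\frac12$ by \eqref{mu2}. On the rest of $\cD_*(P)\cap\cC$, we have $\tau\to\infty$ uniformly. There \eqref{muas} and $q_1<q_*$ give a positive lower bound for $\mu$. This contradicts Proposition \ref{cont}.

Thus $q_\ep\to q_*$. The theorem follows from $t-r=q+kp$ and \eqref{profile}. \qed

\section{Compressible fluids}\label{fluid}

We prove Theorem \ref{euler}. Let $\mathfrak h(\rho)=\int_{\bar\rho}^\rho\mathsf P'(\varrho)\varrho^{-1}d\varrho$, and let $(\cU,\rho,v)$ be a development of \eqref{E}.

The particle paths are timelike for \eqref{acoustic}, so each meets $\Sigma$ exactly once. Hence $\cU$ deformation retracts onto $\Sigma$ and is simply connected. The vorticity obeys a homogeneous linear equation along these paths, so it vanishes. The second equation of \eqref{E} then says that
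\[
v\cdot dx-\big(\tfrac12|v|^2+\mathfrak h(\rho)\big)dt
\]
is closed. It equals $d\phi$ for a potential $\phi$, which we normalize to vanish on $\Sigma\cap\{r\ge1\}$.

The first equation of \eqref{E} becomes
\begin{equation}\label{pot}
-\phi_{tt}-2\nabla\phi\cdot\nabla\phi_t-\pa_i\phi\,\pa_j\phi\,\pa_i\pa_j\phi+\mathsf P'(\rho)\Delta\phi=0,
\end{equation}
where $\rho=\mathfrak h^{-1}(-\phi_t-\frac12|\nabla\phi|^2)$. This is \eqref{eq} with the inverse metric \eqref{acoustic}. On the unit sphere, $\Gamma=1+\frac12\bar\rho\,\mathsf P''(\bar\rho)$. The data of $\phi$ are supported in the unit ball and have size $O(\ep)$ in $H^{20}\times H^{19}$.

Conversely, every development of \eqref{pot} with these data gives a development of \eqref{E} on the same domain. The two families of developments therefore correspond, and Theorems \ref{main} and \ref{bdry} complete the proof. \qed

\begin{thebibliography}{99}
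\bibitem{AS} L. Abbrescia and J. Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.
\bibitem{ASY} L. Abbrescia, J. Speck and D. Yu, \emph{Two global stability theorems for small-data 3D compressible Euler solutions: Unique maximal globally hyperbolic developments with gradient-blowup \& smooth global existence in the entire spacetime}, arXiv:2609.08158.
\bibitem{A} S. Alinhac, \emph{Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II}, Acta Math. 182 (1999), 1--23.
\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969), 329--335.
\bibitem{C86} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986), 267--282.
\bibitem{C07} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society, 2007.
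\bibitem{CM} D. Christodoulou and S. Miao, \emph{Compressible Flow and Euler's Equations}, International Press, 2014.
\bibitem{ERS} F. Eperon, H. Reall and J. Sbierski, \emph{Predictability of subluminal and superluminal wave equations}, Comm. Math. Phys. 368 (2019), 585--626.
\bibitem{GKE} T. Grava, C. Klein and J. Eggers, \emph{Shock formation in the dispersionless Kadomtsev--Petviashvili equation}, arXiv:1505.06453.
\bibitem{H} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem{J} F. John, \emph{Blow-up for quasi-linear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.
\bibitem{JK} F. John and S. Klainerman, \emph{Almost global existence to nonlinear wave equations in three space dimensions}, Comm. Pure Appl. Math. 37 (1984), 443--455.
\bibitem{K86} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23 (1986), 293--326.
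\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.
\bibitem{MH} Y. Ma and H. Huang, \emph{A conformal-type energy inequality on hyperboloids and its application to quasi-linear wave equation in $\R^{3+1}$}, preprint, 2017.
\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian Geometry}, Academic Press, 1983.
\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. 237 (2024).
\bibitem{S} J. Speck, \emph{Shock Formation in Small-Data Solutions to 3D Quasilinear Wave Equations}, Math. Surveys Monogr. 214, Amer. Math. Soc., 2016.
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{W1} Q. Wang, \emph{On the exterior stability of nonlinear wave equations}, arXiv:1808.02415.
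\bibitem{W2} Q. Wang, \emph{On global dynamics of 3-D irrotational compressible fluids}, arXiv:2407.13649.
\bibitem{Wh} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\end{thebibliography}
\end{document}
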